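\documentclass[12pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nek}{,\ldots,}
\newcommand{\inv}{^{-1}}
\newcommand{\dbC}{\mathbb{C}}
\newcommand{\dbF}{\mathbb{F}}
\newcommand{\dbP}{\mathbb{P}}
\newcommand{\dbU}{\mathbb{U}}
\newcommand{\dbZ}{\mathbb{Z}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}

\begin{document}

\title[Essential Massey products of every length]{Essential Massey products of every length $n\geq4$ in Galois cohomology}
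\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-empty triple Massey product of degree one classes in mod-$p$ Galois cohomology always contains $0$.
We prove that no greater length has this property.
For every $n\geq4$ and every prime $p\geq n-1$ we exhibit a non-empty $n$-fold Massey product which does not contain $0$, for instance over the field of rational functions in $2p+1$ complex variables.
We also show, for every prime $p$, that the vanishing of a Massey product cannot be tested on subproducts of bounded length.
\end{abstract}

\maketitle

Which profinite groups occur as the absolute Galois group $G_F$ of a field $F$?
One approach to this question goes through the Massey products in $H^*(F)=H^*(G_F,\dbZ/p)$, where $p$ is a prime.
Given $\chi_1\nek\chi_n\in H^1(F)$, their $n$-fold Massey product $\langle\chi_1\nek\chi_n\rangle$ is a subset of $H^2(F)$ (see \S\ref{sec:Massey}).
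It is called \textsl{essential} when it is non-empty and $0$ is not among its elements.
After work of Hopkins and Wickelgren \cite{HoW15} and of Min\'a\v c and T\^an \cite{MT17} for $p=2$, it was proved by Matzri \cite{Mat14}, by Efrat and Matzri \cite{EM17}, and by Min\'a\v c and T\^an \cite{MT16} that no triple Massey product of this kind is essential.

The Massey vanishing conjecture of Min\'a\v c and T\^an (\cite{MT17}, \cite{MT16}) asserts the same for every length $n\geq3$.
The main results for $n\geq4$ are the following:
\begin{enumerate}
\item[1)]
the conjecture is true for number fields, for all $n$ and $p$ (Harpaz and Wittenberg \cite{HaW23});
\item[2)]
it is true for all fields when $n=4$ and $p=2$ (Merkurjev and Scavia \cite{MS23a});
\item[3)]
it is false when $n=4$ and $p$ is odd: there are essential products of the form $\langle a,b,c,a\rangle$ (Min\'a\v c, T\^an and Tho \cite{MTT26}).
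\end{enumerate}
As is pointed out in \cite[\S1.3]{MTT26}, a counterexample cannot be lengthened by appending characters, because $\langle\chi_1\nek\chi_{n+1}\rangle$ is empty unless $\langle\chi_1\nek\chi_n\rangle$ contains $0$.
So 3) leaves open the possibility that the theorem of \cite{EM17} has an analog in some greater length, or even in all large lengths.
We show that it has none.

\begin{mainthm}
Let $n\geq4$ and let $p\geq n-1$ be a prime.
Let $L$ be a field of characteristic $0$ containing a root of unity of order $p$, and let $a,b,c\in H^1(L)$ be such that $a\cup b$ and $b\cup c$ are $\dbF_p$-linearly independent.
Let $F$ be the function field of the product of the $(p-1)$-dimensional Severi--Brauer varieties of these two classes.
Then the $n$-fold Massey product
\[
\langle a,\underbrace{b\nek b}_{n-2},c\rangle
\]
is essential over $F$, and over every finite extension of $F$ of degree prime to $p$.
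\end{mainthm}

Thus $n=3$ is the only length for which the Massey vanishing conjecture holds for all primes and all fields.
In every other length it fails for all but finitely many primes.

There is also a completely explicit form of the example.
Let
\[
F=\dbC(y,x_0\nek x_{p-1},z_0\nek z_{p-1}),
\]
and let $f,g\in F$ be the norms from $F(y^{1/p})$ of $\sum_jx_jy^{j/p}$ and $\sum_jz_jy^{j/p}$.
Then the Massey product of Kummer classes $\langle (f),(y)\nek(y),(g)\rangle$ is essential in each of the lengths $4,5\nek p+1$ (Example \ref{ex:rational}).

We do not decide whether essential products exist when $n>p+1$; see Remark \ref{rem:range}.
For a fixed prime and unbounded length we prove the following weaker statement, in which the long product may be empty.

\begin{thmA}
For every prime $p$ and every $k\geq2$ there exist $n>k$, a field $F\supseteq\dbC$, and $\chi_1\nek\chi_n\in H^1(F)$ such that $\langle\chi_1\nek\chi_{n-1}\rangle$ and $\langle\chi_2\nek\chi_n\rangle$ contain $0$, but $\langle\chi_1\nek\chi_n\rangle$ does not.
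\end{thmA}

Both theorems come from lower bounds for the transcendence degree of a field over which a Massey product contains $0$.
The tool is the Euler characteristic of the structure sheaf of a smooth projective model, taken modulo $p$.
A function field for which this number is nonzero, and which splits $t$ independent Brauer classes of order $p$, has transcendence degree at least $t(p-1)$ (\S\ref{sec:splitting}).
If $\langle a,b\nek b,c\rangle$ contains $0$ over $F$, then the associated unitriangular representation of $G_F$ cuts out a tower of fields, in general not Galois over $F$, along which the Euler characteristic does not change modulo $p$ (\S\ref{sec:congruences}).
At the top of the tower the matrix relations say that \textsl{three} cup products vanish.
This forces $\trdeg_LF\geq3(p-1)$ (Theorem \ref{thm:bound}), whereas the field in the Main Theorem has transcendence degree $2(p-1)$ over $L$.

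The closest earlier work is \cite{MTT26}.
From it we take the idea of testing the conjecture on the function field of a product of two Severi--Brauer varieties; such varieties were used earlier in \cite{MS23b} to produce empty fourfold products.
The obstruction in \cite{MTT26} is a different one, namely the bidegree of a resultant.
Our defining systems are of the kind introduced by Sharifi \cite{Sha07} and developed in \cite{LLSWW23}.
The use of coherent Euler characteristics modulo $p$ is familiar from the theory of degree formulas (\cite{Zai10}, \cite{Hau13}, \cite{ELW15}), and from the study of $p$-groups acting on varieties (see, e.g., \cite{KZ24}).
In particular, Proposition \ref{prop:dimension} is a variant of the incompressibility theorem of Karpenko and Merkurjev for products of Severi--Brauer varieties \cite{KaM08}.

\section{Massey products}
\label{sec:Massey}

Let $G$ be a profinite group acting trivially on $\dbZ/p$, let $n\geq2$, and let $\chi_1\nek\chi_n\in H^1(G)=\Hom(G,\dbZ/p)$.
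All cochains and homomorphisms are continuous.
A \textbf{defining system} on $\chi_1\nek\chi_n$ is a family of $1$-cochains $c_{ij}$, with $1\leq i\leq j\leq n$ and $(i,j)\neq(1,n)$, such that $c_{ii}=\chi_i$ and $\partial c_{ij}=\sum_{l=i}^{j-1}c_{il}\cup c_{l+1,j}$.
The \textbf{Massey product} $\langle\chi_1\nek\chi_n\rangle$ is the set of classes in $H^2(G)$ of the cocycles $\sum_{l=1}^{n-1}c_{1l}\cup c_{l+1,n}$ attached to all defining systems.

We will only use the description of this set by matrices.
Let $\dbU_{n+1}$ be the group of upper unitriangular $(n+1)\times(n+1)$-matrices over $\dbF_p$, and let $\bar\dbU_{n+1}$ be its quotient obtained by forgetting the entry $(1,n+1)$.
The entries of a homomorphism $\rho$ from $G$ to one of these groups satisfy
\begin{equation}
\label{eq:entries}
\rho_{ij}(\sigma\tau)=\rho_{ij}(\sigma)+\rho_{ij}(\tau)+\sum_{i<l<j}\rho_{il}(\sigma)\rho_{lj}(\tau).
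\end{equation}
We call $(\rho_{12}\nek\rho_{n,n+1})$ the \textbf{superdiagonal} of $\rho$.

\begin{prop}[Dwyer {\cite[Th.\ 2.4]{Dwy75}}]
\label{prop:Dwyer}
The Massey product $\langle\chi_1\nek\chi_n\rangle$ is non-empty if and only if $(\chi_1\nek\chi_n)$ is the superdiagonal of a homomorphism $G\to\bar\dbU_{n+1}$.
It contains $0$ if and only if $(\chi_1\nek\chi_n)$ is the superdiagonal of a homomorphism $G\to\dbU_{n+1}$.
\end{prop}

Sign conventions play no role here, since the signs on the superdiagonal can be changed by conjugating with a diagonal matrix.

From now on every field is assumed to have characteristic $0$ and to contain a fixed root of unity $\zeta$ of order $p$.
We use $\zeta$ to identify $\dbZ/p$ with $\mu_p$, and hence $H^2(F)$ with the $p$-torsion of $\Br(F)$.
The Kummer class of $f\in F^\times$ is denoted by $(f)\in H^1(F)$.
Cohomology classes keep their names after restriction to a larger field.

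\begin{prop}
\label{prop:nonempty}
Let $a,b,c\in H^1(F)$ satisfy $b\neq0$ and $a\cup b=b\cup c=0$.
If $3\leq n\leq p+1$, then the $n$-fold Massey product $\langle a,b\nek b,c\rangle$ is non-empty.
\end{prop}
\begin{proof}
Let $J\in\dbU_{n-1}$ be the unipotent Jordan block.
As $n-1\leq p$ we have $J^p=1$, so we may let $\sigma\in G_F$ act on $W=\dbF_p^{n-1}$ by $J^{b(\sigma)}$.
The last coordinate $\epsilon\colon W\to\dbZ/p$ is $G_F$-equivariant.
Consider the equivariant map $\dbF_p[G_F/\Ker(b)]\to W$ which sends the trivial coset to the last basis vector.
Its composition with $\epsilon$ is the augmentation, which by Shapiro's lemma induces the corestriction $H^1(\Ker(b))\to H^1(F)$.
Since $b\cup c=0$, the norm criterion for cyclic algebras \cite[\S4.7]{GS06} shows that $c$ is such a corestriction.
Hence there is a $1$-cocycle $w\colon G_F\to W$ with $\epsilon\circ w=c$.
Then
\[
\rho''(\sigma)=\begin{pmatrix}J^{b(\sigma)}&w(\sigma)\\0&1\end{pmatrix}
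\]
is a homomorphism $G_F\to\dbU_n$ with superdiagonal $(b\nek b,c)$.

Now carry out the same construction with $-b,-a$ in place of $b,c$, and compose the result with the automorphism $X\mapsto(X^\dagger)\inv$ of $\dbU_n$, where $\dagger$ is the reflection in the antidiagonal.
As $J^\dagger=J$, we obtain a homomorphism $\rho'\colon G_F\to\dbU_n$ with superdiagonal $(a,b\nek b)$ whose lower right block is $J^b$.
This is also the upper left block of $\rho''$.
Placing $\rho'$ on the indices $1\nek n$ and $\rho''$ on the indices $2\nek n+1$ therefore gives a homomorphism $G_F\to\bar\dbU_{n+1}$ with superdiagonal $(a,b\nek b,c)$.
\end{proof}

\section{Geometric preliminaries}
\label{sec:prelim}

By a \textbf{function field} over $L$ we mean a finitely generated field extension $K$ of $L$.
It is \textbf{regular} if $L$ is algebraically closed in $K$.
A \textbf{model} of $K$ is a smooth projective integral $L$-scheme $X$ with function field $K$.
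Models exist by resolution of singularities, and the dimensions of the spaces $H^i(X,\calO_X)$ are birational invariants.
So we may set
\[
e(K/L)=\sum_i(-1)^i\dim_LH^i(X,\calO_X).
\]
For a purely transcendental extension $e(K/L)=1$.
If $L\subseteq L'\subseteq K$ and $L'/L$ is finite, then $X$ is also a model over $L'$, so
\begin{equation}
\label{eq:constants}
e(K/L)=[L':L]\,e(K/L').
\end{equation}
If $L'/L$ is any extension such that $K\otimes_LL'$ is a domain, with field of fractions $K'$, then flat base change gives
\begin{equation}
\label{eq:basechange}
e(K'/L')=e(K/L).
\end{equation}

\begin{lem}
\label{lem:invariants}
Let $\tilde K/K$ be a finite Galois extension of function fields over $L$, with group $\Gamma$.
Then $\tilde K$ has a model $X$ on which $\Gamma$ acts.
The $L[\Gamma]$-modules $V^i=H^i(X,\calO_X)$ satisfy
\[
e(\tilde K^\Delta/L)=\sum_i(-1)^i\dim_L(V^i)^\Delta
\]
for every subgroup $\Delta$ of $\Gamma$.
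If $E\subseteq\tilde K$ is a finite Galois extension of $L$, then the $V^i$ are $E$-vector spaces on which $\Gamma$ acts semilinearly.
\end{lem}
\begin{proof}
Normalize a model of $K$ in $\tilde K$ and apply functorial resolution of singularities \cite[Ch.\ 3]{Kol07} to obtain $X$.
The quotient $X/\Delta$ is a projective variety with function field $\tilde K^\Delta$, and $H^i(X/\Delta,\calO)=(V^i)^\Delta$.
Quotient singularities in characteristic $0$ are rational \cite[\S5.1]{KoM98}, so the cohomology of the structure sheaf does not change when we pass to a resolution of $X/\Delta$.
The last assertion holds because $E\subseteq H^0(X,\calO_X)$.
\end{proof}

\begin{lem}
\label{lem:regular}
Let $F$ be a regular function field over $L$, let $K/F$ be an extension of $p$-power degree, and let $L'\subseteq K$ be a finite extension of $L$.
If $p\nmid e(K/L')$, then $K$ is regular over $L'$.
\end{lem}
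\begin{proof}
Let $L^*$ be the algebraic closure of $L$ in $K$.
Then $[L^*:L]=[FL^*:F]$ divides $[K:F]$.
Hence $[L^*:L']$ is a power of $p$.
By (\ref{eq:constants}) it divides $e(K/L')$, so it is $1$.
\end{proof}

\begin{lem}
\label{lem:crossed}
Let $E/L$ be a finite Galois extension with group $B$, and let $\gamma\colon B^2\to E^\times$ be a $2$-cocycle whose class in $\Br(L)$ has order $p$.
Let $V$ be a finite-dimensional $E$-vector space with $\beta$-semilinear bijections $u_\beta$, $\beta\in B$, such that $u_\beta u_{\beta'}=\gamma(\beta,\beta')u_{\beta\beta'}$.
Then $p\mid\dim_EV$.
\end{lem}
\begin{proof}
The space $V$ is a module over the crossed product of $E/L$ and $\gamma$.
This is a central simple $L$-algebra of degree $[E:L]$, whose index $m$ is divisible by $p$.
Its simple module has dimension $[E:L]\,m$ over $L$, so $m$ divides $\dim_EV$.
\end{proof}

\section{Splitting fields of Brauer classes}
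\label{sec:splitting}

\begin{prop}
\label{prop:dimension}
Let $\alpha_1\nek\alpha_t\in H^2(L)$ be $\dbF_p$-linearly independent, and let $K$ be a regular function field over $L$ which splits all of them.
\begin{enumerate}
\item[(a)]
If $p\nmid e(K/L)$, then $\trdeg_LK\geq t(p-1)$.
\item[(b)]
Suppose that $\alpha_j$ is the class of a Severi--Brauer variety $X_j$ of dimension $p-1$ for each $j$, and that $K$ is a finite extension of $F=L(X_1\times\cdots\times X_t)$.
Then $e(K/L)\equiv[K:F]\pmod p$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $X$ be a model of $K$, let $d=\dim X$, and let $\bar X$ be its base change to an algebraic closure of $L$.
The map $\Br(X)\to\Br(K)$ is injective, and there is an exact sequence
\[
\Pic(\bar X)^{G_L}\xrightarrow{\ \delta\ }\Br(L)\longrightarrow\Br(X)
\]
\cite[\S3.5, \S5.4]{CTS21}.
Hence there are line bundles $\calL_1\nek\calL_t$ on $\bar X$, with Galois-invariant classes, such that $\delta(\calL_j)=\pm\alpha_j$.

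Let $\calL$ be a line bundle with Galois-invariant class such that $\delta(\calL)$ has order $p$.
It is defined over a finite Galois extension $E/L$, over which it is isomorphic to all its conjugates.
A choice of such isomorphisms gives semilinear operators on $H^i(X_E,\calL)$, which compose according to a $2$-cocycle representing $\pm\delta(\calL)$.
By Lemma \ref{lem:crossed}, $p$ divides $\dim H^i(\bar X,\calL)$ for every $i$.

By the Riemann--Roch theorem,
\[
P(k_1\nek k_t)=\sum_i(-1)^i\dim H^i(\bar X,\calL_1^{k_1}\otimes\cdots\otimes\calL_t^{k_t})
\]
is a polynomial of total degree at most $d$.
Its part of degree $d$ is $(\sum_jk_jh_j)^d/d!$, where $h_j=c_1(\calL_j)$.
We have $P(0\nek0)=e(K/L)$.
By the previous paragraph and the independence of the $\alpha_j$, the integer $P(k_1\nek k_t)$ is divisible by $p$ whenever some $k_j$ is not.
Apply to $P$ the forward difference operator $p-1$ times in each variable, and evaluate at the origin.
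The result is
\[
D=\sum_{0\leq k_1\nek k_t<p}\Bigl(\prod_{j=1}^t(-1)^{p-1-k_j}\binom{p-1}{k_j}\Bigr)P(k_1\nek k_t),
\]
and therefore $D\equiv e(K/L)\pmod p$.

(a) \quad
If $d<t(p-1)$, then $D=0$, so $p\mid e(K/L)$.

(b) \quad
Here $d=t(p-1)$, so $D$ is the intersection number $h_1^{p-1}\cdots h_t^{p-1}$.
We may choose $X$ with a morphism to $X_1\times\cdots\times X_t$ inducing the inclusion $F\subseteq K$, and take for $\calL_j$ the pullback of $\calO(1)$ from $\bar X_j\cong\dbP^{p-1}$.
Then $D=[K:F]$.
\end{proof}

We will need to apply (a) to cup products of characters which are not defined over the base field.
The following twist makes this possible.

\begin{lem}
\label{lem:twist}
Let $K$ be a function field over $L$, and let $\psi_1\nek\psi_m\in H^1(K)$ be linearly independent.
Suppose that the fixed field $M$ of $\bigcap_i\Ker(\psi_i)$ is regular over $L$.
Let $L^\sharp=L(t_1\nek t_m)$, where the $t_i$ are new variables.
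Then $K(t_1\nek t_m)$ has a finite extension $K^\sharp$, regular over $L^\sharp$, such that $e(K^\sharp/L^\sharp)=e(M/L)$ and $\psi_i=(t_i)$ in $H^1(K^\sharp)$ for all $i$.
\end{lem}
\begin{proof}
Write $\psi_i=(f_i)$ with $f_i\in K^\times$, and set
\[
K^\sharp=K(t_1\nek t_m)[Y_1\nek Y_m]/(Y_i^p-f_i/t_i\ :\ 1\leq i\leq m).
\]
For $E=L(t_1^{1/p}\nek t_m^{1/p})$ we have $K^\sharp\otimes_{L^\sharp}E\cong M(t_1^{1/p}\nek t_m^{1/p})$, and this is a field which is regular over $E$.
Hence $K^\sharp$ is a field which is regular over $L^\sharp$.
Two applications of (\ref{eq:basechange}) give $e(K^\sharp/L^\sharp)=e(M/L)$.
Finally, $f_i/t_i$ is a $p$th power in $K^\sharp$.
\end{proof}

\section{Congruences for Euler characteristics}
\label{sec:congruences}

An extension of degree $p$ may change the Euler characteristic modulo $p$.
We now give three situations in which it does not change.
The first one provides the bottom of our tower of fields, and the second one its successive steps.

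\begin{prop}
\label{prop:bottom}
Let $a,b,c\in H^1(L)$ be linearly independent, and suppose that $a\cup b$ and $b\cup c$ are linearly independent in $H^2(L)$.
Let $L'/L$ be the extension cut out by $a$ and $c$.
Let $F$ be a regular function field over $L$, and let $\rho',\rho''\colon G_F\to\dbU_3$ be homomorphisms with superdiagonals $(a,b)$ and $(b,c)$, respectively.
Then:
\begin{enumerate}
\item[(a)]
the map $(a,b,c,\rho'_{13},\rho''_{13})\colon G_F\to\dbF_p^5$ is surjective;
\item[(b)]
the fixed field $M$ of the subgroup $\{a=c=\rho'_{13}=\rho''_{13}=0\}$ of $G_F$ satisfies $e(M/L')\equiv e(F/L)\pmod p$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) \quad
Let $\Gamma$ be the group of all $(X',X'')\in\dbU_3\times\dbU_3$ with $X'_{23}=X''_{12}$.
Its commutator subgroup is the central subgroup $Z\cong(\dbZ/p)^2$ given by the two corner entries, and $\Gamma/Z\cong(\dbZ/p)^3$.
So $Z$ is the Frattini subgroup of $\Gamma$.
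Since $F/L$ is regular, $a,b,c$ remain independent over $F$.
Thus $(\rho',\rho'')$ maps $G_F$ onto $\Gamma/Z$, and hence onto $\Gamma$.

\medskip

(b) \quad
Let $\tilde K/F$ be the corresponding extension with group $\Gamma$, and let $V^i$ be as in Lemma \ref{lem:invariants}.
Let $E/L$ be the extension cut out by $a,b,c$.
Then $\tilde K^Z=FE$, and we identify $\Gamma/Z$ with $B=\Gal(E/L)$.
Let $\sigma\in\Gamma$ be the element with $b(\sigma)=1$ whose other four coordinates are $0$.
It has order $p$, its fixed field is $M$, and it induces a generator of $\Gal(E/L')$.
By Galois descent, $\dim_{L'}(V^i)^\sigma=\dim_EV^i$.
Therefore
\[
e(M/L')=\sum_i(-1)^i\dim_EV^i.
\]

Decompose $V^i=\bigoplus_\nu V^i_\nu$ according to the characters $\nu\colon Z\to\mu_p$.
As $Z$ is central and $\mu_p\subseteq L$, each summand is a $\Gamma$-stable $E$-subspace.
For $\beta\in B$ let $u_\beta\in\Gamma$ be the lift of $\beta$ with both corner entries $0$.
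If $\nu(x,y)=\zeta^{kx+ly}$, then on $V^i_\nu$ we have
\[
u_\beta u_{\beta'}=\zeta^{k\,a(\beta)b(\beta')+l\,b(\beta)c(\beta')}\,u_{\beta\beta'}.
\]
The Brauer class of this cocycle is $k(a\cup b)+l(b\cup c)$, which is nonzero for $\nu\neq1$.
By Lemma \ref{lem:crossed}, $p\mid\dim_EV^i_\nu$ for all such $\nu$.
Consequently,
\[
e(M/L')\equiv\sum_i(-1)^i\dim_E(V^i)^Z=e(FE/E)=e(F/L)\pmod p.
\qedhere
\]
\end{proof}

\begin{prop}
\label{prop:step}
Let $K$ be a function field over $L$, and let $\rho\colon G_K\to\dbU_3$ be an epimorphism such that $\rho_{12}$ is the restriction of some $b\in H^1(L)$.
Let $K_1$ and $K_2$ be the fixed fields of the subgroups $\{\rho_{23}=0\}$ and $\{\rho_{23}=\rho_{13}=0\}$, respectively.
Then $e(K_2/L)\equiv e(K_1/L)\pmod p$.
\end{prop}
\begin{proof}
Let $\tilde K$ be the fixed field of $\Ker(\rho)$, and let $V$ be one of the $\dbU_3$-modules $V^i$ of Lemma \ref{lem:invariants}.
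It is a vector space over the degree $p$ extension $E/L$ cut out by $b$.
Let $Z$ be the center of $\dbU_3$, and let $\sigma$ be the elementary matrix with $1$ at the entry $(1,2)$.
Then $K_2=\tilde K^{\langle\sigma\rangle}$ and $K_1=\tilde K^{\langle\sigma\rangle Z}$.
As $\sigma$ has order $p$ and induces a generator of $\Gal(E/L)$, Galois descent gives
\[
\dim_LV^{\langle\sigma\rangle}=\dim_EV,\qquad\dim_LV^{\langle\sigma\rangle Z}=\dim_EV^Z.
\]
So it is enough to show that $\dim_EV\equiv\dim_EV^Z\pmod p$.

The matrices with entry $(1,2)$ equal to $0$ form a normal subgroup $A\cong(\dbZ/p)^2$, which acts $E$-linearly on $V$.
Write $V=\bigoplus_\nu V_\nu$, where $\nu$ ranges over $\Hom(A,\mu_p)$.
The semilinear bijection $\sigma$ maps $V_\nu$ onto $V_{\nu'}$, where $\nu'(x)=\nu(\sigma\inv x\sigma)$, so these two spaces have the same dimension.
Since $[\sigma,A]=Z$, we have $\nu'\neq\nu$ whenever $\nu$ is nontrivial on $Z$.
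Hence the characters which are nontrivial on $Z$ fall into orbits of size $p$, and the congruence follows.
\end{proof}

The third congruence is needed only for Theorem A.

\begin{lem}
\label{lem:commutator}
Let $\tilde K/K$ be a Galois extension of function fields over $\dbC$ whose group $\Gamma$ is a finite $p$-group.
Then $e(\tilde K/\dbC)\equiv e(\tilde K^{[\Gamma,\Gamma]}/\dbC)\pmod p$.
\end{lem}
\begin{proof}
An irreducible complex representation of $\Gamma$ is either trivial on $[\Gamma,\Gamma]$, or else it has no nonzero $[\Gamma,\Gamma]$-invariants and its dimension is divisible by $p$.
Now use Lemma \ref{lem:invariants}.
\end{proof}

\section{Fields over which a Massey product contains $0$}
\label{sec:bound}

In the next theorem there is no restriction on the prime $p$.

\begin{thm}
\label{thm:bound}
Let $a,b,c\in H^1(L)$ be linearly independent, and suppose that $a\cup b$ and $b\cup c$ are linearly independent in $H^2(L)$.
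Let $F$ be a regular function field over $L$ with $p\nmid e(F/L)$.
If for some $n\geq4$ the $n$-fold Massey product $\langle a,b\nek b,c\rangle$ contains $0$ over $F$, then
\[
\trdeg_LF\geq3(p-1).
\]
\end{thm}
\begin{proof}
Proposition \ref{prop:Dwyer} gives a homomorphism $\rho\colon G_F\to\dbU_{n+1}$ with superdiagonal $(a,b\nek b,c)$.
Write
\[
r=\rho_{13},\qquad s_j=\rho_{j,n+1}\quad(1\leq j\leq n).
\]
Thus $s_n=c$.
For $3\leq j\leq n$ let
\[
G_j=\{\sigma\in G_F\ |\ a(\sigma)=r(\sigma)=0,\ \ s_j(\sigma)=s_{j+1}(\sigma)=\cdots=s_n(\sigma)=0\}.
\]
By (\ref{eq:entries}), this is an open subgroup of $G_F$.
Let $F_j$ be its fixed field.
Then $F_n\subseteq F_{n-1}\subseteq\cdots\subseteq F_3$, and all these fields contain the extension $L'/L$ cut out by $a$ and $c$.
Note that $b\neq0$ in $H^1(L')$.

\medskip

\noindent
Step I: {\sl For $3\leq j\leq n-1$ the map $(b,s_j)\colon G_{j+1}\to\dbF_p^2$ is surjective, and $e(F_j/L')\equiv e(F/L)\pmod p$.}

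We use descending induction on $j$.
For $j=n-1$ both assertions follow from Proposition \ref{prop:bottom}, applied to the upper left and the lower right $3\times3$-blocks of $\rho$.

Let $3\leq j\leq n-2$.
For $\sigma,\tau\in G_{j+2}$, equation (\ref{eq:entries}) reads
\[
\begin{split}
s_{j+1}(\sigma\tau)&=s_{j+1}(\sigma)+s_{j+1}(\tau),\\
s_j(\sigma\tau)&=s_j(\sigma)+s_j(\tau)+b(\sigma)s_{j+1}(\tau).
\end{split}
\]
Hence
\[
\begin{pmatrix}1&b&s_j\\0&1&s_{j+1}\\0&0&1\end{pmatrix}\colon G_{j+2}\longrightarrow\dbU_3
\]
is a homomorphism.
By the induction hypothesis it maps onto the Frattini quotient of $\dbU_3$, so it is an epimorphism.
In particular, $(b,s_j)$ maps $G_{j+1}=G_{j+2}\cap\{s_{j+1}=0\}$ onto $\dbF_p^2$.
Moreover, Proposition \ref{prop:step} applies over the base field $L'$, with $K=F_{j+2}$, $K_1=F_{j+1}$ and $K_2=F_j$.
It gives $e(F_j/L')\equiv e(F_{j+1}/L')\pmod p$, which completes the induction.

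\medskip

By Proposition \ref{prop:bottom}(a) we have $(G_F:G_n)=p^3$, and by Step I, $(G_{j+1}:G_j)=p$ for $3\leq j\leq n-1$.
Thus $(G_F:G_3)=p^n$.
Further, $p\nmid e(F_3/L')$, so $F_3$ is regular over $L'$ by Lemma \ref{lem:regular}.

\medskip

\noindent
Step II: {\sl Three vanishing cup products.}

Let $K$ be the fixed field of the subgroup
\[
G_K=\{\sigma\in G_F\ |\ a(\sigma)=0,\ \ s_4(\sigma)=\cdots=s_n(\sigma)=0\}.
\]
It contains $L'$, because $n\geq4$.
By (\ref{eq:entries}), $r$ and $s=s_3$ restrict to homomorphisms on $G_K$, and the intersection of their kernels is $G_3$.
Since $G_K$ is the preimage of a subgroup of index $p^{n-2}$ of $\dbU_{n+1}$, we have $(G_K:G_3)\geq p^2$.
So $r,s\in H^1(K)$ are linearly independent, and they cut out the field $F_3$.

As $n\geq4$, we have $\rho_{23}=\rho_{34}=b$.
For $\sigma,\tau\in G_K$, equation (\ref{eq:entries}) for the entries $(1,4)$, $(2,n+1)$ and $(1,n+1)$ becomes
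\[
\begin{split}
\rho_{14}(\sigma\tau)&=\rho_{14}(\sigma)+\rho_{14}(\tau)+r(\sigma)b(\tau),\\
s_2(\sigma\tau)&=s_2(\sigma)+s_2(\tau)+b(\sigma)s(\tau),\\
s_1(\sigma\tau)&=s_1(\sigma)+s_1(\tau)+r(\sigma)s(\tau).
\end{split}
\]
Therefore
\begin{equation}
\label{eq:three}
r\cup b=b\cup s=r\cup s=0\quad\text{in }H^2(K).
\end{equation}

\medskip

\noindent
Step III: {\sl The bound.}

Apply Lemma \ref{lem:twist} to $K/L'$ and the characters $r,s$.
We obtain a regular function field $K^\sharp$ over $L^\sharp=L'(t_1,t_2)$, of transcendence degree $\trdeg_LF$, such that $e(K^\sharp/L^\sharp)=e(F_3/L')$ is prime to $p$.
By (\ref{eq:three}), $K^\sharp$ splits the classes
\[
(t_1)\cup b,\qquad(t_2)\cup b,\qquad(t_1)\cup(t_2)
\]
of $H^2(L^\sharp)$.
These are linearly independent.
Indeed, suppose that their linear combination with coefficients $k_1,k_2,k_3\in\dbF_p$ is $0$.
Its residue at $t_1=0$ gives $k_1b+k_3(t_2)=0$ in $H^1(L'(t_2))$.
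As $b\neq0$ in $H^1(L')$, this implies that $k_1=k_3=0$.
The residue at $t_2=0$ then gives $k_2=0$.
Proposition \ref{prop:dimension}(a) now shows that $\trdeg_LF\geq3(p-1)$.
\end{proof}

\begin{rem}
The corner entry $s_1=\rho_{1,n+1}$ was used only to obtain the third relation in (\ref{eq:three}).
For $n=3$ the entry $(1,4)$ is itself the corner entry, so one of the three relations is missing.
This is in accordance with \cite{EM17}.
\end{rem}

For independent characters a similar argument gives a bound which is quadratic in the length, and this is what lies behind Theorem A.

\begin{proof}[Proof of Theorem A]
Set $l=2p^k$ and $m=2l$.
A matrix in $\dbU_{m+1}$ has $m-k+1$ diagonal blocks of size $k+1$ on consecutive indices.
Let $Q$ be the image of the resulting homomorphism $\dbU_{m+1}\to\dbU_{k+1}^{m-k+1}$.
The group $\dbU_{k+1}$ acts faithfully on the $p^k$ vectors of $\dbF_p^{k+1}$ with last coordinate $1$.
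So $Q$ acts faithfully on $R=\dbC(x_1\nek x_N)$ by permuting the variables, where
\[
N=(m-k+1)p^k<mp^k=l^2.
\]
Let $F=R^Q$, and let $\chi_1\nek\chi_m\in H^1(F)$ be the characters given by the superdiagonal entries.
They are linearly independent.
By Proposition \ref{prop:Dwyer}, the Massey product of any $j$ consecutive ones contains $0$ for $2\leq j\leq k$.

We claim that $0\notin\langle\chi_1\nek\chi_m\rangle$.
Otherwise there is a homomorphism $\rho\colon G_F\to\dbU_{m+1}$ with this superdiagonal.
It is onto, as the superdiagonal gives the Frattini quotient of $\dbU_{m+1}$.
Let $\tilde K$ be the fixed field of $\Ker(\rho)$.
The subfield of $\tilde K$ fixed by the commutator subgroup of $\dbU_{m+1}$ is the extension $F_1/F$ cut out by $\chi_1\nek\chi_m$.
This is also a subextension of $R/F$.
A model of $R$ has $H^0(\calO)=\dbC$ and $H^i(\calO)=0$ for $i>0$, so $e(F_1/\dbC)=1$ by Lemma \ref{lem:invariants}.
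By Lemma \ref{lem:commutator}, $e(\tilde K/\dbC)\equiv1\pmod p$.

Let $\Delta$ be the subgroup of $\dbU_{m+1}$ consisting of the matrices whose off-diagonal entries $(i,j)$ vanish unless $i\leq l+1\leq j$.
Its commutator subgroup $Z$ is obtained by requiring $i<l+1<j$ instead.
Let $K=\tilde K^\Delta$.
The entries $\rho_{i,l+1}$, $i\leq l$, and $\rho_{l+1,j}$, $j\geq l+2$, restrict to $2l$ independent characters of $G_K$, which cut out $\tilde K^Z$.
By (\ref{eq:entries}), the $l^2$ products $\rho_{i,l+1}\cup\rho_{l+1,j}$ are $0$ in $H^2(K)$.
By Lemma \ref{lem:commutator} again, $e(\tilde K^Z/\dbC)\equiv1\pmod p$.
Lemma \ref{lem:twist} now gives a regular function field over $\dbC(t_1\nek t_{2l})$, of transcendence degree $N$ and with Euler characteristic prime to $p$, which splits $(t_i)\cup(t_j)$ whenever $i\leq l<j$.
Taking residues one sees that these $l^2$ classes are independent.
Proposition \ref{prop:dimension}(a) yields $N\geq l^2(p-1)$.
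This contradiction proves the claim.

Finally, take a shortest sequence of at least two consecutive characters among $\chi_1\nek\chi_m$ whose Massey product does not contain $0$.
Its length $n$ exceeds $k$, and it has the required property.
\end{proof}

\section{Essential Massey products}
\label{sec:essential}

\begin{thm}
\label{thm:essential}
Let $4\leq n\leq p+1$, and let $a,b,c\in H^1(L)$ be such that $a\cup b$ and $b\cup c$ are linearly independent.
Let $F$ be a regular function field over $L$ which splits these two classes, and suppose that $p\nmid e(F/L)$ and $\trdeg_LF<3(p-1)$.
Then the $n$-fold Massey product $\langle a,b\nek b,c\rangle$ is essential over $F$.
\end{thm}
\begin{proof}
Here $p$ is odd, so $b\cup b=0$.
Taking the cup product with $b$, we see that in any linear relation between $a,b,c$ in $H^1(L)$ the coefficients of $a$ and $c$ vanish.
As $b\neq0$, the three characters are linearly independent over $L$, and hence also over $F$.
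The Massey product is non-empty by Proposition \ref{prop:nonempty}, and it does not contain $0$ by Theorem \ref{thm:bound}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $F'/F$ be a finite extension of degree prime to $p$, and let $L^*$ be the algebraic closure of $L$ in $F'$.
As $F/L$ is regular, $[L^*:L]$ divides $[F':F]$.
So the restriction $H^2(L)\to H^2(L^*)$ is injective.
Replacing $L$ and $F$ by $L^*$ and $FL^*$, we may therefore assume that $F'$ is regular over $L$.
It splits $a\cup b$ and $b\cup c$ and has transcendence degree $2(p-1)$.
By Proposition \ref{prop:dimension}(b), $p\nmid e(F'/L)$.
Hence Theorem \ref{thm:essential} applies to $F'$.
\end{proof}

\begin{exam}
\label{ex:rational}
Let $k$ be any field of characteristic $0$ containing $\zeta$, and let $F=k(y,x_0\nek x_{p-1},z_0\nek z_{p-1})$ be the field of rational functions in $2p+1$ variables.
Choose $\theta$ with $\theta^p=y$, and set
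\[
\xi_i=\sum_{j=0}^{p-1}x_j(\zeta^i\theta)^j,\quad
\eta_i=\sum_{j=0}^{p-1}z_j(\zeta^i\theta)^j,\quad
f=\prod_{i=0}^{p-1}\xi_i,\quad g=\prod_{i=0}^{p-1}\eta_i.
\]
Then $f,g$ are norms from $F(\theta)$ to $F$, so $(f)\cup(y)=(y)\cup(g)=0$ in $H^2(F)$.
The elements $\theta,\xi_i,\eta_i$ generate $F(\theta)$ over $k$, so they are algebraically independent.
Hence $L=k(f,y,g)$ is a field of rational functions in three variables, and $(f)\cup(y)$, $(y)\cup(g)$ are linearly independent in $H^2(L)$.
Moreover,
\[
F\otimes_LL(\theta)=F(\theta)=L(\theta)(\xi_1\nek\xi_{p-1},\eta_1\nek\eta_{p-1})
\]
is purely transcendental over $L(\theta)$.
Thus $F/L$ is regular of transcendence degree $2(p-1)$, and $e(F/L)=1$ by (\ref{eq:basechange}).
By Theorem \ref{thm:essential}, the $n$-fold product $\langle(f),(y)\nek(y),(g)\rangle$ is essential over $F$ for all $4\leq n\leq p+1$.
\end{exam}

\begin{exam}
In the Main Theorem one may take $L=k(x,y)$, with $k$ as above, and $a=(x)$, $b=(y)$, $c=(x-1)$.
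The residues at $x=0$ and $x=1$ show that the two cup products are independent.
Then $F$ has transcendence degree $2p$ over $k$.

One may also take for $L$ any number field containing $\zeta$.
Choose $b\neq0$, two primes of $L$ not above $p$ which are inert in the extension cut out by $b$, and elements of $L^\times$ whose valuations at these primes are $(1,0)$ and $(0,1)$.
Their Kummer classes can serve as $a$ and $c$.
Then $F$ has transcendence degree $2p-2$ over $L$.
\end{exam}

\begin{rem}
\label{rem:range}
The inequality $n\leq p+1$ enters only through Proposition \ref{prop:nonempty}.
By Theorem \ref{thm:bound}, the product in Example \ref{ex:rational} fails to contain $0$ for every $n\geq4$ and every prime $p$.
But for $n>p+1$ it may be empty, and for $p=2$ and $n=4$ it must be empty, by \cite{MS23a}.
Thus Proposition \ref{prop:nonempty} is false without a restriction on $n$, and our argument does not produce essential Massey products of unbounded length for a fixed prime.
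\end{rem}

\end{document}
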